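\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\NN{\mathbb N}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cc{\curvearrowright}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{The type and associated flow of the Poisson boundary of a simple random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The orbit equivalence relation of a Poisson boundary is hyperfinite, so it is determined by Krieger's associated flow. For a finitely supported random walk on a hyperbolic group this flow is trivial or periodic, which is to say that the boundary is never of type $III_0$.

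We determine which flows occur when the group is arbitrary. The associated flow of a nontrivial Poisson boundary of a walk with finite entropy is trivial, periodic or loosely Kronecker. Conversely, each such flow is obtained from a simple random walk on a finitely generated group. In particular, the Poisson boundary of a simple random walk can have any type $III_\lambda$ with $0\le\lambda\le1$, including type $III_0$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The associated flow}

Let $\Gamma\cc(B,\nu_B)$ be an ergodic nonsingular action of a countable group. Its {\em Maharam extension} is the action on $B\times\RR$ given by
$$g(b,t)=\Big(gb,\ t-\log\frac{d\nu_B\circ g}{d\nu_B}(b)\Big).$$
Translation in the second coordinate induces a flow on the space of ergodic components of this extension, called the {\em associated flow}. It depends only on the measure class of $\nu_B$, and it determines the type as follows.
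$$\begin{array}{c|c}
\textrm{associated flow}&\textrm{type}\\ \hline
\RR\textrm{ acting on itself}& I\textrm{ or }II\\
\textrm{trivial}&III_1\\
\textrm{periodic with period }-\log\lambda&III_\lambda\quad(0<\lambda<1)\\
\textrm{not transitive}&III_0
\end{array}$$
Among amenable actions of type $III$, the associated flow is a complete invariant of orbit equivalence \cite{Kr76,CFW81}.

A {\em random walk} on $\Gamma$ is given by a probability measure $\mu$ whose support generates $\Gamma$ as a semigroup. It has {\em finite entropy} if $-\sum_g\mu(g)\log\mu(g)<\infty$. It is {\em simple} if $\mu$ is uniform on a finite symmetric generating set. The action of $\Gamma$ on the Poisson boundary of $\mu$ is ergodic and amenable \cite{Zi78}. We ask which flows are associated to these actions.

\subsection{Loosely Kronecker flows}

Let $\theta$ be an ergodic pmp (probability-measure-preserving) transformation of a space $\Omega$, not necessarily invertible, and let $f:\Omega\to\RR$ be measurable. The {\em Mackey range} $\cM(\theta,f)$ is the flow defined by translation in $t$ on the algebra of those $\Phi\in L^\infty(\Omega\times\RR)$ which satisfy
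\begin{equation}\label{eqn:mackey}
\Phi(\omega,t)=\Phi(\theta\omega,t-f(\omega)).
\end{equation}
It does not change if $f$ is replaced by a {\em cohomologous} function $f+u\circ\theta-u$. When $\theta$ is invertible and $f$ is positive and integrable, $\cM(\theta,f)$ is the special flow over $\theta$ with roof $f$.

Two ergodic pmp automorphisms are {\em Kakutani equivalent} if they induce isomorphic transformations on some sets of positive measure. An automorphism is {\em loosely Kronecker} if it is Kakutani equivalent to the dyadic odometer. A flow is loosely Kronecker if it is isomorphic to a special flow, with integrable roof, over such an automorphism. Linear flows on the two-torus with irrational slope are loosely Kronecker, and so are horocycle flows of compact hyperbolic surfaces \cite{Ra78}. The Cartesian square of such a horocycle flow is not \cite{Ra79}, nor is any flow of positive entropy.

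\subsection{The main result}

Flows are considered up to isomorphisms that preserve the measure class.

\begin{thm}\label{thm:main}
The following are equivalent for an ergodic nonsingular flow.
\begin{enumerate}
\item It is associated to a nontrivial Poisson boundary of a random walk with finite entropy on a countable group.
\item It is associated to a nontrivial Poisson boundary of a simple random walk on a finitely generated group.
\item It is trivial, periodic or loosely Kronecker.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For every $\lambda\in[0,1]$ there is a simple random walk on a finitely generated group whose Poisson boundary has type $III_\lambda$. For $\lambda=0$ there are continuum many such boundaries, no two of which are orbit equivalent.
\end{cor}

For the last sentence, use linear flows on the torus with different groups of eigenvalues. The groups in (2) can be taken of the form $M\rtimes F$, where $F$ is free of rank two and $M$ is abelian of finite exponent. We do not address whether they can be chosen finitely presented or amenable.

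The closest earlier results point in the opposite direction. Izumi, Neshveyev and Okayasu \cite{INO08} proved that the Poisson boundary of a finitely supported walk on a non-elementary hyperbolic group is never of type $III_0$. Types of boundary measures of free groups had been computed in \cite{RR97,Ok03}. Bowen \cite{Bo14} proved that the stable ratio set of a quasi-conformal measure on the boundary of such a group always contains a number other than $0,1,\infty$. This is the property needed to identify the limit in the ergodic theorems of Bowen and Nevo \cite{BN13}. The stable ratio set is contained in the ratio set, so Corollary \ref{cor:main} shows that neither statement extends to Poisson boundaries of general groups, even for simple random walks.

Connes and Woods \cite{CW89} related the associated flows of product type relations to boundaries of time-dependent walks on $\RR$. Radon--Nikodym cocycles of general stationary actions are studied in \cite{AB26}. We know of no earlier finitely supported walk whose Poisson boundary has type $III_0$.

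\subsection{Organization and discussion of proofs}

The implication (2)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(3) is proved in \S\ref{sec:necessary}. The proof of (3)$\Rightarrow$(2) has two parts. In \S\ref{sec:roofs} we write each flow in (3) as the Mackey range of an integrable function $r$, with prescribed mean, over the shift on $\partial F$. Then we prove Theorem \ref{thm:realize}, which says that every such Mackey range is associated to the Poisson boundary of a simple random walk.

That boundary will be a bundle of locally compact abelian groups over $\partial F$, and the harmonic measure on each fibre will lie in the Haar class. So the Radon--Nikodym cocycle can be read off from indices of compact open subgroups, and the transition probabilities never need to be computed. The starting point (\S\ref{sec:val}) is an action of $F$ on $\FF_p[T]^2$ for which these indices are constant. We write $r$, up to cohomology, as a constant plus an infinite sum of coboundaries $v_k-v_k\circ\sigma$ with suitable coefficients. The $k$-th term is produced by adding $v_k(\xi)$ extra dimensions to the compact open subgroups over $\xi$.

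The difficulty is to do this for all $k$ with one finitely supported measure. We extend $\FF_p[T]^2$ by the permutation module of a recurrent Schreier graph. Large finite pieces of the graph remember long stretches of the geodesic to $\xi$, and the extension cocycle uses this memory to fill the extra dimensions with random bits. Recurrence ensures that the permutation module contributes no entropy, so the bundle is the whole Poisson boundary. In \S\ref{sec:realize} we deduce Theorem \ref{thm:realize} from two lemmas, which are proved in \S\ref{sec:sparse} and \S\ref{sec:module}.

Several ingredients are familiar. Randomizing a lamp at each step, and using recurrence to remove it from the boundary, go back to \cite{KV83}; see \cite{BE17} for permutational wreath products. Boundaries built from local fields appear in \cite{CKW94,BS11}. Prescribing the behaviour of a walk by finite pieces at widely separated scales is in the spirit of \cite{BZ21}.

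\subsection{An example}

The following example fixes notation for the rest of the paper.

\begin{example}[The free group]\label{ex:free}
Let $F=\langle a,b\rangle$. We call $a^{\pm1},b^{\pm1}$ the {\em letters}. The boundary $\partial F$ is the set of infinite reduced words. For $\xi\in\partial F$, let $\xi_n\in F$ be its prefix of length $n$, and let $\sigma\xi=\xi_1^{-1}\xi$ be its shift. Let $\nu$ give mass $\frac14 3^{1-n}$ to each cylinder of length $n\ge1$. Then $\sigma$ preserves $\nu$ and is exact, and $(\partial F,\nu)$ is the Poisson boundary of simple random walk on $F$. For a function $f$ on $\partial F$ we write
$$\delta f=f-f\circ\sigma.$$

Prepending a letter without cancellation divides $\nu$ by $3$. So the associated flow of $F\cc(\partial F,\nu)$ is $\cM(\sigma,\log3)$, which is periodic, and the type is $III_{1/3}$. Adding finitely many terms $\delta v_k$ to a function does not change its Mackey range. Adding infinitely many can: Lemma \ref{lem:odometer} gives a function $1+\sum_k\delta v_k$ whose Mackey range is the suspension of the odometer.
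\end{example}

\section{The associated flow of a walk with finite entropy}\label{sec:necessary}

We use the following published results.

{\bf Entropy.} Let $\mu$ have finite entropy. Let $\omega=(\omega_1,\omega_2,\ldots)$ be the independent increments of the walk, $\theta$ the shift, and $Z_n=\omega_1\cdots\omega_n$. A {\em $\mu$-boundary} is a $\Gamma$-space $X$ with the distribution $\nu_X$ of a measurable map $\mathbf b$ satisfying $\mathbf b(\omega)=\omega_1\mathbf b(\theta\omega)$. Its {\em Furstenberg entropy} is the mean of the integrable function
\begin{equation}\label{eqn:R}
R(\omega)=\log\frac{d\omega_1\nu_X}{d\nu_X}(\mathbf b(\omega)).
\end{equation}
By \cite{KV83}, $-\frac1n\log\mu^{*n}(Z_n)$ converges almost surely to a constant $h(\mu)$. The Furstenberg entropy of a $\mu$-boundary is at most $h(\mu)$, with equality exactly for the Poisson boundary. The Poisson boundary is trivial if and only if $h(\mu)=0$.

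{\bf Kakutani equivalence} (\cite{Fe76,Ka77,ORW82}; see also \cite{JR84}). Bernoulli shifts are loosely Bernoulli, and this property passes to Kakutani equivalent automorphisms and to aperiodic factors. An aperiodic ergodic automorphism is loosely Kronecker if and only if it is loosely Bernoulli with zero entropy. In that case it is {\em evenly} equivalent to the odometer: the two inducing sets can be chosen with the same measure.

By the ergodic theorem, cohomologous integrable functions have the same mean. The next lemma is due to Kochergin \cite{Ko76}. We include a proof because we need to know what the transfer function depends on.

\begin{lem}\label{lem:bounded}
Let $\theta$ be an ergodic pmp transformation, let $f$ be integrable with mean $c$, and let $\epsilon>0$. There is a measurable function $u$ of $f,f\circ\theta,f\circ\theta^2,\ldots$ such that $|f+u\circ\theta-u-c|\le\epsilon$.
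\end{lem}

\begin{proof}
The function $u=\sup_{n\ge0}\sum_{i<n}(f\circ\theta^i-c-\epsilon)$ is finite almost everywhere. It satisfies $f+u\circ\theta-u=\min(f+u\circ\theta,\,c+\epsilon)$, which lies between $\min(f,c+\epsilon)$ and $c+\epsilon$. Now apply the same operation to the negative of this function.
\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(3) in Theorem \ref{thm:main}]
Let $B$ be the Poisson boundary, so that $R$ has mean $h=h(\mu)>0$. Let $\pi:B\times\RR\to Z$ be the map to the associated flow. We write the flow as $z\mapsto t\cdot z$, and we may assume $\pi(b,t)=t\cdot\pi(b,0)$. Since $\pi$ is $\Gamma$-invariant, $z(\omega)=\pi(\mathbf b(\omega),0)$ satisfies
\begin{equation}\label{eqn:z}
z(\theta\omega)=R(\omega)\cdot z(\omega).
\end{equation}
With $u$ as in Lemma \ref{lem:bounded}, replace $R$ by $R+u\circ\theta-u$ and $z$ by $u\cdot z$. Then (\ref{eqn:z}) still holds, $h/2\le R\le 3h/2$, and $z$ is still a function of $\omega_1,\omega_2,\ldots$.

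Extend $\theta$ to the two-sided Bernoulli shift. The map $(\omega,t)\mapsto t\cdot z(\omega)$ exhibits $Z$ as a factor of the special flow over $\theta$ with roof $R$. So $Z$ has an ergodic invariant probability measure in its measure class.

Suppose $Z$ is neither trivial nor periodic. Write it as a special flow over an aperiodic automorphism $\theta_0$, with roof greater than $2h$. This cross-section lifts to the special flow over $\theta$, and the return map to the lift is Kakutani equivalent to $\theta$. Its factor $\theta_0$ is therefore loosely Bernoulli. It remains to show that $\theta_0$ has zero entropy.

Let $x(\omega)$ be the base point of $z(\omega)$. Its distribution is absolutely continuous with respect to the invariant measure of $\theta_0$. By (\ref{eqn:z}), $x(\theta\omega)=\theta_0^{\,e(\omega)}x(\omega)$, where $e$ takes values in $\{0,1\}$ and has positive mean, say $2\kappa$. Let $\mathcal P$ be a finite partition of the base and put $Q(\omega)=(e(\omega),\mathcal P(x(\omega)))$. This finite-valued function can be approximated in probability by functions of $\omega_1,\ldots,\omega_j$. Hence the conditional entropy of $(Q\circ\theta^i)_{0\le i<n}$ given $\omega_1,\ldots,\omega_n$ is $o(n)$.

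Let $Y_n$ be the $\mathcal P$-name of the $\lfloor\kappa n\rfloor$ points preceding $x(\theta^n\omega)$ in its $\theta_0$-orbit. With probability tending to $1$ we have $\sum_{i<n}e(\theta^i\omega)\ge\kappa n$, and then $Y_n$ is determined by $(Q\circ\theta^i)_{0\le i<n}$. So the conditional entropy of $Y_n$ given $\omega_1,\ldots,\omega_n$ is $o(n)$. But $Y_n$ is a function of $\omega_{n+1},\omega_{n+2},\ldots$, so it is independent of $\omega_1,\ldots,\omega_n$. Thus $Y_n$ has entropy $o(n)$. By absolute continuity and the Shannon--McMillan theorem, the entropy of $\theta_0$ with respect to $\mathcal P$ is zero.
\end{proof}

\section{Mackey ranges over the boundary of the free group}\label{sec:roofs}

The purpose of this section is to prove:

\begin{prop}\label{prop:roof}
Let $c>0$. Every trivial, periodic or loosely Kronecker flow is isomorphic to $\cM(\sigma,r)$ for some $r\in L^1(\partial F,\nu)$ with mean $c$.
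\end{prop}

For $m\ge1$, let $\tau^m(\xi)$ be the least $n\ge0$ such that $\sigma^n\xi$ begins with $a^m$. It is finite almost everywhere, and
\begin{equation}\label{eqn:tau}
\tau^m(\xi)=\tau^m(\sigma\xi)+1\quad\textrm{outside a set of measure less than }3^{-m}.
\end{equation}
Because $\sigma$ preserves $\nu$, it follows that $\tau^m$ becomes equidistributed modulo any fixed integer as $m\to\infty$.

Let $O(z)=z+1$ be the odometer on the $2$-adic integers $\ZZ_2$. For a function $f$ on $\ZZ_2$ and $i\in\ZZ$, let $f^{(i)}$ be the Birkhoff cocycle, defined by $f^{(0)}=0$ and $f^{(i+1)}(z)=f^{(i)}(z)+f(z+i)$.

\begin{lem}\label{lem:odometer}
There are measurable maps $u:\partial F\to\ZZ_2$ and $r_0:\partial F\to\ZZ$, with $r_0$ integrable and $u\circ\sigma=u+r_0$, such that the following hold.
\begin{enumerate}
\item The map $(\xi,i)\mapsto u(\xi)+i$ sends the measure class of $\partial F\times\ZZ$ to the Haar class. Moreover $\int f^{(r_0(\xi))}(u(\xi))\,d\nu(\xi)=\int f\,dz$ for every bounded Borel function $f$.
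\item Every bounded measurable function $\Psi$ on $\partial F\times\ZZ$ with $\Psi(\xi,i)=\Psi(\sigma\xi,i-r_0(\xi))$ is a function of $u(\xi)+i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_k=2^{k^2}$. By truncating $-\tau^m$ for a large $m$, we obtain a locally constant $\phi_k:\partial F\to\ZZ/L_k\ZZ$ with $\nu(\phi_k\circ\sigma\ne\phi_k+1)\le L_k^{-3}$. Its distribution is within $L_k^{-1}$ of uniform in total variation. After composing with powers of $\sigma$, we may assume there are $n_1<n_2<\cdots$ such that $\phi_k$ depends only on the letters in positions $(n_k,\,n_{k+1}-k]$.

Define $v_k\in\{0,\ldots,L_k-1\}$ by $v_k\equiv\phi_{k+1}-\phi_k \pmod{L_k}$, and set
$$r_0=1+\sum_k\delta v_k,\qquad S_k=\sum_{j<k}v_j,\qquad u_k=\phi_k-S_k\in\ZZ/L_k\ZZ.$$
We have $\|\delta v_k\|_1\le2L_k^{-2}$. So the sum defining $r_0$ is almost surely finite, and $r_0$ is integrable with mean $1$. Since $u_{k+1}\equiv u_k\pmod{L_k}$, the $u_k$ define a map $u$ to $\ZZ_2$. Almost surely $u_k\circ\sigma-u_k=1+\delta S_k=r_0$ for all large $k$. So $u\circ\sigma=u+r_0$.

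(1) The formula $I(f)=\int f^{(r_0)}(u)\,d\nu$ defines a finite signed measure of total mass $1$. It is $O$-invariant, because $I(f\circ O-f)=\int (f(u\circ\sigma)-f(u))\,d\nu=0$. So $I$ is Haar measure. By construction $I$ is absolutely continuous with respect to the image class. That class is ergodic for $O$, since $\sigma$ is ergodic. So it is the Haar class.

(2) Let $\eta=\sigma^{n_{k+1}}\xi$. The functions $\phi_{k+1}(\xi)$ and $v_j(\xi)$, $j>k$, depend only on $\eta$. Therefore $\sum_{j<n_{k+1}}r_0(\sigma^j\xi)$ equals $S_{k+1}(\xi)$ plus a function of $\eta$. It follows that $\Psi(\xi,i)$ is a function of the pair $(i-S_{k+1}(\xi),\eta)$.

Now $i-S_{k+1}\equiv i+u_k-\phi_{k+1}\pmod{L_k}$. Also $0\le S_k=o(L_k)$, while $v_k$ is asymptotically uniform on $[0,L_k)$, by mixing of the Markov chain of letters. So for each fixed $i$, the integer $i-S_{k+1}$ lies in $(-L_k,0]$ with probability tending to $1$. Hence there are uniformly bounded functions $G_k$ such that, for each $i$,
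$$\Psi(\xi,i)=G_k(u_k(\xi)+i,\eta)\quad\textrm{with probability tending to }1.$$
The function $u_k$ depends only on the first $n_{k+1}-k$ letters, and $\Psi(\cdot,i)$ is approximated in $L^1$ by functions of these letters. These letters and $\eta$ are asymptotically independent in total variation. By Fubini's theorem, for any finite set of values of $i$ we can find points $\eta_k$ such that $G_k(u_k+i,\eta_k)\to\Psi(\cdot,i)$ in $L^1$ for all these $i$. So $\Psi$ is a limit in measure of functions of $u+i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:roof}]
{\bf Loosely Kronecker flows}. Write the flow as a special flow over a loosely Kronecker automorphism. By cutting the roof into equal parts and then inducing, we can make the mean of the roof equal to $c$. By even equivalence, the flow is then a special flow over the map induced by $O$ on some set $E$, with a roof $f$ satisfying $\int_Ef\,dz=c$. Extend $f$ by zero, so that the flow is $\cM(O,f)$. By Lemma \ref{lem:bounded} we may replace $f$ by a bounded function with mean $c$.

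Put $r(\xi)=f^{(r_0(\xi))}(u(\xi))$. It is integrable with mean $c$, by Lemma \ref{lem:odometer}(1). If $G$ satisfies (\ref{eqn:mackey}) for $(O,f)$, then $G(u(\xi),t)$ satisfies it for $(\sigma,r)$. This correspondence is injective and commutes with translations. To see that it is onto, let $\Phi$ satisfy (\ref{eqn:mackey}) for $(\sigma,r)$. For almost every $t$, Lemma \ref{lem:odometer}(2) applies to the function $(\xi,i)\mapsto\Phi(\xi,t+f^{(i)}(u(\xi)))$. So this function has the form $G(u(\xi)+i,t)$. Comparing $i$ with $i+1$ gives $G(z,t)=G(z+1,t-f(z))$, and taking $i=0$ gives $\Phi(\xi,t)=G(u(\xi),t)$.

{\bf Periodic flows}. Let $L$ be the period and let $j(\xi)$ be the length of the initial run of $a$'s in $\xi$. Since $\nu(j=n)=3^{-n}/2$ for $n\ge1$, there is a bounded integer-valued function $G$ such that
$$r(\xi)=L\big(1_{\{\xi_1=b\}}+G(j(\xi))\big)$$
has mean $c$. Consider the words which read $a^{-1}ba^{-1}$ in positions $n+1,n+2,n+3$, and let $J_n$ replace the middle letter by $b^{-1}$. This map preserves measure and lowers $\sum_{i<n+3}r\circ\sigma^i$ by exactly $L$. So if $\Phi$ satisfies (\ref{eqn:mackey}), then $\Phi(\xi,t)=\Phi(J_n\xi,t-L)$ on the domain of $J_n$. The map $J_n$ fixes the first $n$ letters. Its domain has measure bounded below and is asymptotically independent of any fixed cylinder. Approximating $\Phi$ by functions of $t$ and finitely many letters, we conclude that $\Phi$ is $L$-periodic in $t$. Then $\Phi$ is $\sigma$-invariant, so it is a function of $t$ modulo $L$. Conversely, every such function satisfies (\ref{eqn:mackey}).

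{\bf The trivial flow}. Take $r=c'+1_{\{\xi_1=b\}}+\sqrt2\cdot1_{\{\xi_1=a\}}$, with $c'$ chosen to give mean $c$. The same argument, used also with the replacement $bab\to ba^{-1}b$, shows that $\Phi$ has periods $1$ and $\sqrt2$. So it is constant.
\end{proof}

\section{A linear action of the free group}\label{sec:val}

This section sets notation and records some elementary facts.

\subsection{Simple random walk on $F$}

The {\em height} of $g\in F$ with respect to $\xi\in\partial F$ is
$$\beta_\xi(g)=\lim_{n\to\infty}\big(n-|g^{-1}\xi_n|\big).$$
It increases by one at each step along a geodesic ray towards $\xi$.

From now on $(h_n)_{n\ge0}$ is simple random walk on $F$ started at the identity, and $\xi$ is its limit point when the two appear together. Almost surely $|h_n|/n\to1/2$ and $\beta_\xi(h_n)/n\to1/2$. So there is a finite random constant $C_0$ with
\begin{equation}\label{eqn:drift}
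\beta_\xi(h_n)\ge n/4-C_0\quad\textrm{for all }n\ge0.
\end{equation}
Since the Cayley graph is a tree, the walk visits every vertex of every ray $[h_n,\xi)$. The sequence $(h_n^{-1}\xi)$ is stationary. With $\xi'=h_1^{-1}\xi$, one step of this sequence is described by
\begin{equation}\label{eqn:step}
\begin{array}{l}
\xi'=\sigma\xi\textrm{ with probability }3/4,\textrm{ and then }\xi\textrm{ has conditional law }\nu;\\
\xi=\sigma\xi'\textrm{ with probability }1/4,\textrm{ and then }\xi'\textrm{ has conditional law }\nu.
\end{array}
\end{equation}

\subsection{Valuations}

Let $p$ be an odd prime and let $M_0=\FF_p[T]^2$, with standard basis $e_1,e_2$. The degree of a vector is the maximum of the degrees of its entries. Let $F$ act on $M_0$ by
$$a=\begin{pmatrix}T&-1\\1&0\end{pmatrix},\qquad b=JaJ^{-1},\qquad\textrm{where } J=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$
Attach to the letters $a,a^{-1},b,b^{-1}$ the four distinct lines in $\FF_p^2$ spanned by $e_1$, $e_2$, $e_1+e_2$, $e_1-e_2$, and denote the line of $s$ by $\ell_s$. Each letter $s$ has determinant $1$ and degree $1$. Its coefficient of $T$ has image $\ell_s$ and kernel $\ell_{s^{-1}}$.

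The constant vectors $\FF_p^2$ generate $M_0$ as an $F$-module. Indeed $Te_1=ae_1-e_2$ and $Te_2=a^{-1}e_2-e_1$, and multiplication by $T$ commutes with $F$.

\begin{lem}\label{lem:val}
For each $\xi\in\partial F$ there is a function $\val_\xi:M_0\to\ZZ\cup\{\infty\}$, Borel in $\xi$, with the following properties.
\begin{enumerate}
\item The sets $\cO_j(\xi)=\{x:\val_\xi(x)\ge j\}$ are subspaces, and $\dim\cO_j(\xi)/\cO_{j+1}(\xi)=1$ for all $j\in\ZZ$.
\item $\val_\xi(gx)=\val_{g^{-1}\xi}(x)+\beta_\xi(g)$ and $\val_\xi(Tx)=\val_\xi(x)-1$.
\item $\val_\xi(x)\ge-\deg x$, and $\val_\xi(x)=0$ for $x\in\FF_p^2\setminus\ell_{\xi_1}$.
\item For $d,d'\ge0$, the space $\{x:\deg x\le d,\ \val_\xi(x)\ge-d'\}$ has dimension at most $d+d'+2$.
\end{enumerate}
\end{lem}

\begin{proof}
Work over the local field $K=\FF_p((T^{-1}))$. If the leading coefficient of $w\in K^2$ is not in $\ell_{s^{-1}}$, then $\deg(sw)=\deg w+1$ and the leading coefficient of $sw$ lies in $\ell_s$. On the lines spanned by such vectors, $s$ therefore contracts the projective metric by the factor $p^{-2}$. So each $\xi$ determines a line $Kw_\xi$, with leading coefficient in $\ell_{\xi_1}$, such that $Kw_\xi=\xi_1Kw_{\sigma\xi}$. Define
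$$\val_\xi(x)=\deg w_\xi-\deg\det(x,w_\xi).$$
Then $\val_\xi(\xi_1x)=\val_{\sigma\xi}(x)+1$. This gives (2), and (3) is immediate. The quotients in (1) have dimension at most one because $x\mapsto\det(x,w_\xi)$ takes values in $K$. By (2) and (3) every integer is a value of $\val_\xi$, so the dimension is one.

For (4), scale $w_\xi$ to have degree $0$, and suppose for instance that its second entry has degree $0$. Given the second entry of $x$, the condition $\val_\xi(x)\ge-d'$ determines the first entry up to a polynomial of degree at most $d'$.
\end{proof}

\section{Mackey ranges as associated flows of Poisson boundaries}\label{sec:realize}

Let $\Pi=\{3,5,7,11\}$ and $c_*=\log3+\sum_{p\in\Pi}\log p$. The implication (3)$\Rightarrow$(2) of Theorem \ref{thm:main} follows from Proposition \ref{prop:roof} and the next theorem.

\begin{thm}\label{thm:realize}
Let $r\in L^1(\partial F,\nu)$ have mean $c_*$. There are a finitely generated group $\Gamma=M\rtimes F$, with $M$ abelian of finite exponent, and a simple random walk on $\Gamma$ whose Poisson boundary is nontrivial and has associated flow $\cM(\sigma,r)$.
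\end{thm}

The word $a^kb$ occurs with positive frequency in almost every $\xi$. So we can fix integers $\Delta_k^0\ge4^k$ such that, with probability at least $1-2^{-k}$,
\begin{equation}\label{eqn:supply}
\#\big\{n\le\tfrac12j\sqrt{\Delta_k^0}:\ \xi_n\textrm{ ends with }a^kb\big\}\ge2j+k\quad\textrm{for all }j\ge1.
\end{equation}

\begin{defn}\label{defn:sparse}
A sequence $(v_k)_{k\ge1}$ of locally constant functions $\partial F\to\ZZ_{\ge0}$ is {\em sparse} if there are integers $\Delta_k\ge\Delta_k^0$ such that for all $k$,
$$\sqrt{\Delta_{k+1}}\ge\Delta_k(\|v_k\|_\infty+1)\qquad\textrm{and}\qquad\|\delta v_k\|_1\le2^{-k}/\Delta_k.$$
\end{defn}

For a sparse sequence, the sum $\sum_k\delta v_k$ is almost surely finite, and it is integrable with mean zero. The two lemmas below are proved in the next two sections.

\begin{lem}\label{lem:sparse}
If $r\in L^1(\partial F,\nu)$ has mean $c_*$, then there are sparse sequences $(v^p_k)_k$, $p\in\Pi$, such that $r$ is cohomologous to
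\begin{equation}\label{eqn:r}
\log3+\sum_{p\in\Pi}\Big(1+\sum_k\delta v_k^p\Big)\log p.
\end{equation}
\end{lem}

\begin{lem}\label{lem:module}
Let $p$ be an odd prime and let $(v_k)$ be sparse. There exist
\begin{itemize}
\item an $\FF_p[F]$-module $M\supset M_0$, a finite subspace $W$ which generates it, and an $\FF_p$-linear projection $P:M\to M_0$;
\item a Borel field of locally compact abelian groups $A_\xi$, with Haar measures $m_\xi$, over an invariant conull subset of $\partial F$, and an action of $F$ by isomorphisms $g:A_\xi\to A_{g\xi}$;
\item a Borel field of homomorphisms $\Lambda_\xi:M\to A_\xi$ with dense image, such that $\Lambda_{g\xi}(gx)=g\Lambda_\xi(x)$;
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(a)] $\dim(W+sW)$ is the same for all four letters $s$.
\item[(b)] $m_\xi(\xi_1E)=p^{-1-\sum_k\delta v_k(\xi)}\,m_{\sigma\xi}(E)$ for Borel sets $E\subset A_{\sigma\xi}$.
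\item[(c)] Almost surely, the finite groups $\Lambda_\xi(h_nW)$ converge to $\{0\}$, and the closed subgroup they generate is open in $A_\xi$.
\item[(d)] $M/M_0$ is the permutation module of a connected recurrent Schreier graph of $F$, and the image of $W$ is spanned by one vertex.
\item[(e)] For every $\epsilon>0$, all large $n$, every path $h_0,\ldots,h_n$ and every $j\le n$,
$$h_nPh_n^{-1}(h_jW)\subset\spn\{h_ix:\ i\le n,\ x\in M_0,\ \deg x\le\epsilon n\}.$$
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:realize} given Lemmas \ref{lem:sparse} and \ref{lem:module}]
We may assume $r$ is the function (\ref{eqn:r}). Apply Lemma \ref{lem:module} to each $p\in\Pi$. In this proof $M$, $M_0$, $W$, $P$, $A_\xi$, $m_\xi$, $\Lambda_\xi$ denote the products over $\Pi$ of the resulting objects.

{\bf The walk}. Let $\Gamma=M\rtimes F$. Let $\mu$ be the law of $w'sw''$, where $w',w''\in W$ and the letter $s$ are uniform and independent. By (a), the four double cosets $WsW$ have the same size. So $\mu$ is uniform on their union, which is a finite symmetric generating set. With increments $\omega_j=w_j's_jw_j''$ we have
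$$Z_n=x_nh_n,\qquad h_n=s_1\cdots s_n,\qquad x_n=\sum_{j=1}^n(h_{j-1}w_j'+h_jw_j'').$$

{\bf A $\mu$-boundary}. Let $X=\{(\xi,y):y\in A_\xi\}$, with the $\sigma$-finite measure $m=\int m_\xi\,d\nu(\xi)$. For $x\in M$ and $g\in F$ put
$$xg\cdot(\xi,y)=(g\xi,\ gy+\Lambda_{g\xi}(x)).$$
This is a nonsingular action of $\Gamma$. The subgroup $M$ preserves $m$, and it acts ergodically on each fibre because $\Lambda_\xi(M)$ is dense. In particular $\Gamma\cc(X,m)$ is ergodic.

By (c), the map $\mathbf b(\omega)=(\xi,\lim_n\Lambda_\xi(x_n))$ is defined almost surely. It satisfies $\mathbf b(\omega)=\omega_1\mathbf b(\theta\omega)$, so its law $\nu_X$ makes $X$ a $\mu$-boundary. Given the path $(h_n)$, the second coordinate of $\mathbf b$ is a sum of independent uniform elements of the groups $\Lambda_\xi(h_nW)$. It is therefore Haar distributed on the compact subgroup they generate, which is open by (c). So $\nu_X\ll m$. Being stationary, $\nu_X$ is quasi-invariant, and by ergodicity it is equivalent to $m$.

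{\bf Its associated flow}. We compute with $m$. An invariant function on the Maharam extension is invariant under $M$, so it is a function $\Phi(\xi,t)$. By (b) and Example \ref{ex:free},
\begin{equation}\label{eqn:modular}
\frac{dm\circ\xi_1}{dm}(\sigma\xi,y)=e^{-r(\xi)}.
\end{equation}
So $\Phi$ is invariant under $F$ if and only if $\Phi(\xi,t)=\Phi(\sigma\xi,t-r(\xi))$. The associated flow of $X$ is therefore $\cM(\sigma,r)$.

{\bf Its Furstenberg entropy}. Since $\nu_X$ and $m$ are equivalent, the function (\ref{eqn:R}) is cohomologous to $\log\frac{d\omega_1m}{dm}(\mathbf b(\omega))$. By (\ref{eqn:modular}), the latter equals $r(\xi)$ in the first case of (\ref{eqn:step}) and $-r(\xi')$ in the second. So the Furstenberg entropy of $X$ is $(\frac34-\frac14)c_*=c_*/2>0$.

{\bf Maximality}. It remains to prove $h(\mu)\le c_*/2$. Let $\bar\mu$ and $\bar Z_n$ be the images of $\mu$ and $Z_n$ in $\Gamma/M_0$. Let $e_y$ be the basis vector of a vertex $y$ in one of the Schreier graphs of (d). By recurrence there is almost surely a time $j$ at which the image of $h_jW$ contains $e_y$. Conditionally on $(h_n)$, from then on $e_y\bar Z_n$ and $\bar Z_n$ have the same law. So the total variation distance between their unconditional laws tends to zero. It follows that every bounded $\bar\mu$-harmonic function is constant on cosets of $M/M_0$. Hence $\bar\mu$ has the same Poisson boundary as simple random walk on $F$, and $h(\bar\mu)=\frac12\log3$.

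The element $Z_n$ is determined by $\bar Z_n$ together with $x_n'=h_nPh_n^{-1}x_n\in M_0$. Fix $\epsilon>0$. With probability tending to $1$,
$$|h_n|\ge(\tfrac12-\epsilon)n,\qquad |h_j|\le(\tfrac12+\epsilon)n,\qquad|h_j^{-1}h_n|\le(\tfrac12+\epsilon)n\qquad\textrm{for all }j\le n.$$
For each $g\in F$ fix a word $\eta(g)\in\partial F$ that begins with $g$. On the above event, $\beta_{\eta(h_n)}(h_j)\ge|h_n|-|h_j^{-1}h_n|\ge-2\epsilon n$. So by (e) and Lemma \ref{lem:val}, the $p$-component of $x_n'$ lies in
$$\{x:\ \deg x\le(\tfrac12+2\epsilon)n,\ \val_{\eta(h_n)}(x)\ge-3\epsilon n\}.$$
This space depends only on $h_n$ and has dimension at most $(\frac12+5\epsilon)n+2$. Thus, with probability tending to $1$, $Z_n$ lies in a fixed set of cardinality at most
$$\exp\big((\tfrac12\log3+\epsilon)n\big)\prod_{p\in\Pi}p^{(\frac12+5\epsilon)n+2}.$$
Since $\epsilon$ is arbitrary, $h(\mu)\le c_*/2$. So $X$ is the Poisson boundary.
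\end{proof}

\section{Proof of Lemma \ref{lem:sparse}}\label{sec:sparse}

Two primes are used to approximate real numbers. Two pairs of primes are used alternately, so that consecutive terms of each sequence are far apart in scale.

For $i\ge2$ let $(p_i,q_i)$ be $(3,5)$ if $i$ is even and $(7,11)$ if $i$ is odd. Choose positive integers $a_i,b_i$ such that
$$\epsilon_i:=a_i\log p_i-b_i\log q_i\in(0,2^{-i}).$$
By the mean ergodic theorem, the functions $\delta f$ with $f$ locally constant are dense in the mean zero subspace of $L^1$. So we can choose locally constant real functions $f_1,f_2,\ldots$ one after another with
$$\Big\|r-c_*-\sum_{j\le i}\delta f_j\Big\|_1\le\eta_{i+1}.$$
Here $\eta_2\ge\eta_3\ge\cdots$ tend to zero, and $\eta_{i+1}$ may be chosen as small as we like in terms of $f_1,\ldots,f_{i-1}$. We have $\|\delta f_i\|_1\le2\eta_i$ for $i\ge2$.

Since $\int_0^1|\lfloor x+t\rfloor-\lfloor y+t\rfloor|\,dt=|x-y|$, there is $t_i\in[0,1)$ such that $g_i=\lfloor f_i/\epsilon_i+t_i\rfloor$ satisfies $\|\delta g_i\|_1\le2\eta_i/\epsilon_i$. For $i\ge2$ and $k=\lfloor i/2\rfloor$ define
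$$v_k^{p_i}=a_i(\|g_i\|_\infty+g_i),\qquad v_k^{q_i}=b_i(\|g_i\|_\infty-g_i).$$
For each prime, let $\Delta_k$ be the least integer allowed by $\Delta_k^0$, $\Delta_{k-1}$ and $v_{k-1}$ in Definition \ref{defn:sparse}. It depends only on $f_1,\ldots,f_{i-2}$. So $\eta_i$ can be taken small enough that $\|\delta v_k\|_1\le2^{-k}/\Delta_k$ for both $p_i$ and $q_i$. All four sequences are then sparse.

The function (\ref{eqn:r}) equals $c_*+\sum_{i\ge2}\epsilon_i\delta g_i$. Its difference from $r$ is
$$\delta\Big(f_1+\sum_{i\ge2}(f_i-\epsilon_ig_i)\Big),$$
and this series converges uniformly because $|f_i-\epsilon_ig_i|\le\epsilon_i$. \qed

\section{Proof of Lemma \ref{lem:module}}\label{sec:module}

Fix $p$, a sparse sequence $(v_k)$, and integers $\Delta_k$ as in Definition \ref{defn:sparse}. Put $n_k=8\Delta_k(\|v_k\|_\infty+1)$.

\subsection{The extra dimensions}

For each $k$ we will choose integers $m_k,D_k$ and an array $\gamma_k(j,i)\in\FF_p$. Write $\tau_k=\tau^{m_k}$ and $\alpha_k(\xi)=\xi_{\tau_k(\xi)}\in F$. For $i\ge0$ define
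$$z_{k,i}(\xi)=T^{i\Delta_k}\alpha_k(\xi)e_2\in M_0.$$
The word $\alpha_k(\xi)^{-1}\xi$ begins with $a$, so Lemma \ref{lem:val} gives
$$\val_\xi z_{k,i}(\xi)=\tau_k(\xi)-i\Delta_k.$$
Define
\begin{align*}
U_k(\xi)&=\spn\{z_{k,i}(\xi):\ -\Delta_kv_k(\xi)<\tau_k(\xi)-i\Delta_k\le0\},\\
d_k(\xi)&=\sum_{i\ge0:\ \tau_k(\xi)-i\Delta_k>-\Delta_kv_k(\xi)}\gamma_k(\tau_k(\xi),i)\,z_{k,i}(\xi)\qquad\textrm{if }\tau_k(\xi)\le D_k,
\end{align*}
and $d_k(\xi)=0$ otherwise. The space $U_k(\xi)$ has dimension $v_k(\xi)$. We will take $D_k$ so large that $v_k$ depends only on the first $D_k$ letters. Then $d_k$ depends only on the first $D_k+m_k$ letters.

\begin{lem}\label{lem:good}
The choices can be made so that, almost surely, the following hold for all large $k$.
\begin{enumerate}
\item[(G1)] $n_k\le\tau_k(\xi)\le D_k$, and the distance from $\tau_k(\xi)$ to $\Delta_k\ZZ$ exceeds $\sqrt{\Delta_k}$.
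\item[(G2)] $h_n\alpha_k(h_n^{-1}\xi)=\alpha_k(\xi)$ for all $n\le n_k$.
\item[(G3)] $|v_k(h_n^{-1}\xi)-v_k(\xi)|\le n/(8\Delta_k)$ and $|v_k(\sigma^n\xi)-v_k(\xi)|\le n/\Delta_k$ for all $n\ge0$.
\item[(G4)] $U_k(\xi)\subset\cO_0(\xi)+\spn\{\xi_nd_k(\sigma^n\xi):\ \xi_n\textrm{ ends with }a^kb\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Borel--Cantelli lemma, it suffices to make each condition fail with probability $O(2^{-k})$. We drop the index $k$ from $\Delta,\tau,\alpha,v,\gamma,d,z,U$.

We have $\alpha(\xi)=\xi_1\alpha(\sigma\xi)$ unless $\xi$ begins with $a^{m_k}$. By (\ref{eqn:step}) and stationarity, (G2) fails with probability at most $n_k3^{-m_k}$. The same bound holds for the event $\tau<n_k$. As $m_k\to\infty$, $\tau$ becomes equidistributed modulo $\Delta$, and $\sqrt\Delta\ge2^k$. So (G1) and (G2) fail with probability $O(2^{-k})$ if first $m_k$ and then $D_k$ are large.

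By (\ref{eqn:step}), the increments of the stationary sequence $v(h_n^{-1}\xi)$ have $L^1$ norm $\|\delta v\|_1$. The same is true of $v(\sigma^n\xi)$. By the maximal ergodic inequality, (G3) fails with probability at most $9\Delta\|\delta v\|_1\le9\cdot2^{-k}$.

For (G4), choose the entries of $\gamma$ independently and uniformly at random. Fix $\xi$ satisfying (G1), the second part of (G3), and (\ref{eqn:supply}). For $n\le n_k$ we have $\tau(\sigma^n\xi)=\tau(\xi)-n$ and $\xi_n\alpha(\sigma^n\xi)=\alpha(\xi)$. Therefore
\begin{equation}\label{eqn:row}
\xi_nd(\sigma^n\xi)=\sum_i\gamma(\tau(\xi)-n,i)\,z_i(\xi),
\end{equation}
where the sum is over those $i\ge0$ with $\val_\xi z_i(\xi)>n-\Delta v(\sigma^n\xi)$. By (G3), this threshold lies between $-\Delta v(\xi)$ and $-\Delta v(\xi)+2n$. In particular the vector (\ref{eqn:row}) lies in $U(\xi)+\cO_1(\xi)$. We must show that its $U(\xi)$-components span $U(\xi)$, as $n$ runs over the times at which $\xi_n$ ends with $a^kb$.

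List the basis vectors $z_i(\xi)$ of $U(\xi)$ as $y_1,\ldots,y_{v(\xi)}$ in order of increasing valuation. By (G1), $\val_\xi y_j>-\Delta v(\xi)+j\sqrt\Delta$. So $y_j$ is a term of (\ref{eqn:row}) whenever $n\le\frac12j\sqrt\Delta$, and all such $n$ are at most $n_k$.

Let $\chi$ be a nonzero linear functional on $U(\xi)$, and let $j$ be the largest index with $\chi(y_j)\ne0$. Different values of $n$ in (\ref{eqn:row}) use different rows of $\gamma$. So for $n\le\frac12j\sqrt\Delta$, the values of $\chi$ on the $U(\xi)$-components of (\ref{eqn:row}) are independent and uniform. By (\ref{eqn:supply}), at least $2j+k$ of these $n$ are such that $\xi_n$ ends with $a^kb$. There are fewer than $p^j$ functionals with a given $j$. So (G4) fails with probability at most $\sum_{j\ge1}p^jp^{-2j-k}\le2^{-k}$. By Fubini's theorem we can fix an array $\gamma$ for which (G4) fails with probability $O(2^{-k})$.
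\end{proof}

The next lemma shows that excursions of the walk away from the ray to $\xi$ create no further dimensions.

\begin{lem}\label{lem:confined}
Almost surely, for all large $k$ and all $n\ge0$,
$$h_nd_k(h_n^{-1}\xi)\in U_k(\xi)+\cO_k(\xi).$$
\end{lem}

\begin{proof}
The vector in question is a combination of vectors $h_nz_{k,i}(h_n^{-1}\xi)$. By Lemma \ref{lem:val}(2), (\ref{eqn:drift}) and (G3), each of these has valuation at $\xi$ greater than
$$\beta_\xi(h_n)-\Delta_kv_k(h_n^{-1}\xi)\ \ge\ n/8-C_0-\Delta_kv_k(\xi).$$
If $n>n_k$, this is at least $\Delta_k-C_0$, which exceeds $k$ when $k$ is large.

If $n\le n_k$, then $h_nz_{k,i}(h_n^{-1}\xi)=z_{k,i}(\xi)$ by (G2). Once $\sqrt{\Delta_k}>C_0$, condition (G1) and the bound above force the valuation of this vector to exceed $-\Delta_kv_k(\xi)$. If the valuation is at most $0$, the vector lies in $U_k(\xi)$. Otherwise the valuation exceeds $\sqrt{\Delta_k}\ge k$, again by (G1).
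\end{proof}

\subsection{The groups $A_\xi$}

Define
$$V_j(\xi)=\cO_j(\xi)+\sum_{k\ge j}U_k(\xi),\qquad A_\xi=\varprojlim_jM_0/V_j(\xi).$$
Let $\overline{V_j}(\xi)$ be the closure of the image of $V_j(\xi)$ in $A_\xi$. These open subgroups form a base of neighbourhoods of $0$. A point of $A_\xi$ is a decreasing sequence of cosets in the countable group $M_0$, and this makes $(A_\xi)$ a Borel field.

For large $k$, (G1) shows that the basis vectors of $U_k(\xi)$ have distinct valuations in the interval $(-\Delta_k\|v_k\|_\infty,\,-\sqrt{\Delta_k})$. By Definition \ref{defn:sparse}, these intervals are pairwise disjoint. So for large $j$ the sum defining $V_j(\xi)$ is direct, and
$$\dim V_j(\xi)/V_{j+1}(\xi)=1+v_j(\xi).$$
Thus $\overline{V_j}(\xi)$ is compact for large $j$, and $A_\xi$ is locally compact. We normalize its Haar measure by
$$m_\xi(\overline{V_j}(\xi))=p^{-j-\sum_{k<j}v_k(\xi)}\qquad\textrm{for all large }j.$$

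For almost every $\xi$ and all large $k$ we have $\alpha_k(\xi)=\xi_1\alpha_k(\sigma\xi)$ and $\tau_k(\xi)=\tau_k(\sigma\xi)+1$, and also $v_k(\xi)=v_k(\sigma\xi)$. Together with (G1), this gives $\xi_1U_k(\sigma\xi)=U_k(\xi)$. Hence for large $j$,
$$\xi_1V_j(\sigma\xi)=\cO_{j+1}(\xi)+\sum_{k\ge j}U_k(\xi).$$
This subspace contains $V_{j+1}(\xi)$ and has index $p$ in $V_j(\xi)$. So over an invariant conull set, the action of $F$ on $M_0$ extends to isomorphisms $A_\xi\to A_{g\xi}$, and (b) holds.

\subsection{The module}

Choose integers
$$N_k\ge k\,(D_k+m_k+\Delta_k\|v_k\|_\infty).$$
For a reduced word $w$ of length $N_k$, the vector $d_k(w)$ is well defined. Let $E_k\ge0$ bound the degrees of all the vectors $g\,d_j(w)$ with $j\le k$, $|w|=N_j$ and $|g|\le N_j$. Put $N_k'=k(E_k+N_k+2)$.

Since $F$ is residually finite, for each $k\ge1$ it has a finite quotient $Y_k$ in which the ball of radius $N_k'+2$ embeds. Let $Y_0$ be the trivial quotient, and let $y_k$ be the identity of $Y_k$. We define a right action of $F$ on
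$$\cS=\ZZ\sqcup Y_0\sqcup Y_1\sqcup\cdots.$$
On $\ZZ$, the letter $a$ adds $1$, and $b$ fixes the negative integers. On $Y_k$ both letters act by right multiplication, with one exception: for each $k\ge0$, the $b$-edge from $y_k$ to $y_kb$ is subdivided by the vertex $k\in\ZZ$. So $b$ sends $y_k$ to $k$, and sends $k$ to the element $y_kb$ of $Y_k$. The Schreier graph $\cS$ is a line with one finite graph attached at each vertex. It is connected and recurrent. Its base point is $o=0\in\ZZ$, which is moved by every letter.

We label each oriented edge $(y,s)$ of $\cS$ by a vector $c(y,s)\in M_0$, subject to
\begin{equation}\label{eqn:reverse}
c(ys,s^{-1})=-s^{-1}c(y,s).
\end{equation}
Let $k\ge1$, and let $w=w's$ be a word of length $N_k$, with last letter $s$, such that $bw$ is reduced. Put
$$c(y_kbw',s)=w'^{-1}d_k(w).$$
These edges are distinct, because they lie in the embedded ball. We say that they and their reverses have {\em level} $k$. All other edges have label $0$. Labels of level at most $k$ have degree at most $E_k$.

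Let $M=M_0\oplus\bigoplus_{y\in\cS}\FF_pe_y$, and let $P$ be the projection onto the first summand. Extend the action of $F$ on $M_0$ by
$$s^{-1}e_y=e_{ys}+s^{-1}c(y,s)\qquad\textrm{for every letter }s.$$
By (\ref{eqn:reverse}), the operators attached to $s$ and $s^{-1}$ are mutually inverse. So this defines an action of $F$. Let $W=\FF_p^2\oplus\FF_pe_o$. It generates $M$, since $\FF_p^2$ generates $M_0$ and $\cS$ is connected. Property (d) is clear. Since each letter $s$ moves $o$, we have $W\cap sW=\FF_p^2\cap s\FF_p^2$, which has dimension one. This proves (a).

For a reduced word $g=s_1\cdots s_n$ with prefixes $g_j$, induction gives
\begin{equation}\label{eqn:deposit}
gPg^{-1}e_o=\sum_{j=1}^ng_{j-1}\,c(og_{j-1},s_j).
\end{equation}
The following language is convenient. A {\em particle released at $h\in F$} follows a geodesic in $F$ starting from $h$, and at the same time follows the path in $\cS$ that starts at $o$ and reads the same letters. When it leaves the vertex $g\in F$ along the edge $(y,s)$ of $\cS$, it {\em deposits} the vector $g\,c(y,s)$. By (\ref{eqn:deposit}), $h'Ph'^{-1}(he_o)$ is the sum of the deposits along $[h,h']$.

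A particle never backtracks. So during the first $N_k'$ steps after it enters $Y_k$, it moves outwards in the embedded ball. In this time it crosses exactly one edge of level $k$ if it entered by the letter $b$ and travels at least $N_k$ further steps, and none otherwise. Thus each deposit of level $k$ is of one of two kinds.
\begin{itemize}
\item A {\em proper} deposit is made at the $N_k$-th step after an entry by $b$. It equals $g\,d_k(w)$, where $g\in F$ is the vertex reached at the entry and $w$ is the word read since then.
\item An {\em improper} deposit is made at least $N_k'$ steps after the release.
\end{itemize}

\subsection{Verification of (c) and (e)}

{\bf Property (e)}. For the summand $\FF_p^2$ of $W$ there is nothing to prove. So consider the deposits along $[h_j,h_n]$. This geodesic has length at most $n$, and all its vertices are among $h_0,\ldots,h_n$.

If a proper deposit of level $k$ occurs, then $n\ge N_k$. The deposit is a combination of vectors $gT^{i\Delta_k}e_2$, where $g$ lies on the geodesic and
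$$i\Delta_k\le D_k+\Delta_k\|v_k\|_\infty\le n/k.$$
If an improper deposit of level $k$ occurs, then $n\ge N_k'$. The deposit has the form $gx$, with $g$ on the geodesic and $\deg x\le E_k\le n/k$. This deals with all levels $k\ge1/\epsilon$. Labels of the finitely many lower levels have bounded degree, which is at most $\epsilon n$ when $n$ is large. This proves (e).

{\bf The maps $\Lambda_\xi$}. Now consider particles released at the points $h_n$ which follow the rays $[h_n,\xi)$. Almost surely the following hold.
\begin{enumerate}
\item[(i)] A deposit of level at most $k$, made at the vertex $g$, has valuation at least $\beta_\xi(g)-E_k$.
\item[(ii)] There is $k_0$, independent of $n$, such that every deposit of level $k\ge k_0$ lies in $U_k(\xi)+\cO_k(\xi)\subset V_k(\xi)$.
\end{enumerate}
Statement (i) follows from Lemma \ref{lem:val}. For (ii), a proper deposit equals $g\,d_k(g^{-1}\xi)$ for some vertex $g$ of the ray. The walk visits $g$, so Lemma \ref{lem:confined} applies. An improper deposit has valuation at least $N_k'-C_0-E_k$, by (i) and (\ref{eqn:drift}), and this exceeds $k$ for large $k$.

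By (i) and (ii), for each $j$ every deposit made at a sufficiently great height lies in $V_j(\xi)$. Taking $n=0$, we see that for almost every $\xi$ the limit
$$\Lambda_\xi(x)=\lim_{i\to\infty}\xi_iP\xi_i^{-1}x\in A_\xi$$
exists for $x=e_o$. For $x\in M_0$ it is the canonical image of $x$. The formula is $F$-equivariant, and $M$ is spanned by $M_0$ and the translates of $e_o$. So $\Lambda_\xi$ is defined on all of $M$, for all $\xi$ in an invariant conull set. It is a homomorphism with dense image. By equivariance, $\Lambda_\xi(h_ne_o)$ is the sum of the deposits along $[h_n,\xi)$.

{\bf Property (c)}. All deposits along $[h_n,\xi)$ are made at height at least $\beta_\xi(h_n)$, which tends to infinity. Also $h_n\FF_p^2\subset\cO_{\beta_\xi(h_n)}(\xi)$. So $\Lambda_\xi(h_nW)\to\{0\}$.

Let $K$ be the closed subgroup generated by the groups $\Lambda_\xi(h_nW)$. We use the same notation for vectors in $M_0$ and their images in $A_\xi$. The walk visits every $\xi_n$, and $\xi_n\FF_p^2$ contains a vector of valuation exactly $n$. By Lemma \ref{lem:val}(1), these vectors span $\cO_0(\xi)$ modulo any $\cO_j(\xi)$. So
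$$\cO_0(\xi)\subset K.$$

Let $k$ be large, and suppose $\xi_n$ ends with $a^kb$. The particle released at $\xi_{n-k-1}$ moves along the line to the vertex $k$, and then enters $Y_k$ by the letter $b$ on reaching $\xi_n$. Its first deposit is therefore $\xi_nd_k(\sigma^n\xi)$. It makes no other deposit before reaching height $n+N_k'$. So its later deposits of level at most $k$ lie in $\cO_0(\xi)$, by (i). Its deposits of higher level lie in $V_{k+1}(\xi)$, by (ii). The sum of all its deposits is $\Lambda_\xi(\xi_{n-k-1}e_o)$, which belongs to $K$. Hence
$$\xi_nd_k(\sigma^n\xi)\in K+\overline{V_{k+1}}(\xi).$$
By (G4) it follows that $U_k(\xi)\subset K+\overline{V_{k+1}}(\xi)$. So $\overline{V_k}(\xi)\subset K+\overline{V_{k+1}}(\xi)$ for all large $k$. Iterating this inclusion and using that $K$ is closed, we obtain
$$\overline{V_k}(\xi)\subset\bigcap_j\big(K+\overline{V_j}(\xi)\big)=K$$
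for large $k$. So $K$ is open. This proves (c), and completes the proofs of Lemma \ref{lem:module}, Theorem \ref{thm:realize} and Theorem \ref{thm:main}. \qed

\begin{thebibliography}{ORW82}\small

\bibitem[AB26]{AB26} N. Avraham-Re'em and M. Bj\"orklund, {\em On stationary actions of locally compact groups and their Radon--Nikodym cocycles}. arXiv:2604.09093.

\bibitem[BE17]{BE17} L. Bartholdi and A. Erschler, {\em Poisson--Furstenberg boundary and growth of groups}. Probab. Theory Related Fields 168 (2017).

\bibitem[Bo14]{Bo14} L. Bowen, {\em The type and stable type of the boundary of a Gromov hyperbolic group}. Geom. Dedicata 172 (2014). arXiv:1209.2181.

\bibitem[BN13]{BN13} L. Bowen and A. Nevo, {\em Pointwise ergodic theorems beyond amenable groups}. Ergodic Theory Dynam. Systems 33 (2013).

\bibitem[BZ21]{BZ21} J. Brieussel and T. Zheng, {\em Speed of random walks, isoperimetry and compression of finitely generated groups}. Ann. of Math. 193 (2021).

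\bibitem[BS11]{BS11} S. Brofferio and B. Schapira, {\em Poisson boundary of $GL_d(\mathbb Q)$}. Israel J. Math. 185 (2011).

\bibitem[CKW94]{CKW94} D. Cartwright, V. Kaimanovich and W. Woess, {\em Random walks on the affine group of local fields and of homogeneous trees}. Ann. Inst. Fourier 44 (1994).

\bibitem[CFW81]{CFW81} A. Connes, J. Feldman and B. Weiss, {\em An amenable equivalence relation is generated by a single transformation}. Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[CW89]{CW89} A. Connes and E. J. Woods, {\em Hyperfinite von Neumann algebras and Poisson boundaries of time dependent random walks}. Pacific J. Math. 137 (1989).

\bibitem[Fe76]{Fe76} J. Feldman, {\em New $K$-automorphisms and a problem of Kakutani}. Israel J. Math. 24 (1976).

\bibitem[INO08]{INO08} M. Izumi, S. Neshveyev and R. Okayasu, {\em The ratio set of the harmonic measure of a random walk on a hyperbolic group}. Israel J. Math. 163 (2008).

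\bibitem[JR84]{JR84} A. del Junco and D. Rudolph, {\em Kakutani equivalence of ergodic $\ZZ^n$ actions}. Ergodic Theory Dynam. Systems 4 (1984).

\bibitem[KV83]{KV83} V. Kaimanovich and A. Vershik, {\em Random walks on discrete groups: boundary and entropy}. Ann. Probab. 11 (1983).

\bibitem[Ka77]{Ka77} A. Katok, {\em Monotone equivalence in ergodic theory}. Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).

\bibitem[Ko76]{Ko76} A. Kochergin, {\em On the homology of functions over dynamical systems}. Dokl. Akad. Nauk SSSR 229 (1976).

\bibitem[Kr76]{Kr76} W. Krieger, {\em On ergodic flows and the isomorphism of factors}. Math. Ann. 223 (1976).

\bibitem[Ok03]{Ok03} R. Okayasu, {\em Type III factors arising from Cuntz--Krieger algebras}. Proc. Amer. Math. Soc. 131 (2003).

\bibitem[ORW82]{ORW82} D. Ornstein, D. Rudolph and B. Weiss, {\em Equivalence of measure preserving transformations}. Mem. Amer. Math. Soc. 37 (1982), no. 262.

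\bibitem[RR97]{RR97} J. Ramagge and G. Robertson, {\em Factors from trees}. Proc. Amer. Math. Soc. 125 (1997).

\bibitem[Ra78]{Ra78} M. Ratner, {\em Horocycle flows are loosely Bernoulli}. Israel J. Math. 31 (1978).

\bibitem[Ra79]{Ra79} M. Ratner, {\em The Cartesian square of the horocycle flow is not loosely Bernoulli}. Israel J. Math. 34 (1979).

\bibitem[Zi78]{Zi78} R. Zimmer, {\em Amenable ergodic group actions and an application to Poisson boundaries of random walks}. J. Funct. Anal. 27 (1978).

\end{thebibliography}

\end{document}
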